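\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde O}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\poly}{poly}

\title{Approximate Shortest Paths in $\Ot(\sqrt n+D/\eps)$ Rounds, and the Optimal Dependence on $\eps$ in Distributed and Streaming Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized method for $(1+\eps)$-approximate transshipment and single-source shortest paths (SSSP) in undirected graphs that takes $\Ot(1/\eps)$ iterations and communicates only $\Ot(n)$ edges in all iterations together. We also prove that the exponent of $1/\eps$ cannot be improved. For polynomially bounded weights, we obtain the following bounds for $(1+\eps)$-approximate SSSP.
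\begin{enumerate}
\item \emph{Broadcast CONGEST model:} $\Ot(\sqrt n+D/\eps)$ rounds suffice, where $D$ is the hop diameter. For $D\le\sqrt n$, $\widetilde\Omega(\sqrt n+D/\eps^{1-\delta})$ rounds are necessary.
\item \emph{Broadcast Congested Clique model:} $\Ot(1/\eps)$ rounds suffice and $1/\eps^{1-\delta}$ are necessary.
\item \emph{Multipass Streaming model:} with $\Ot(n)$ space, $\Ot(1/\eps)$ passes suffice and $1/\eps^{1-\delta}$ are necessary.
\end{enumerate}
The lower bounds are unconditional. They hold for every fixed $\delta>0$ and all $n^{-c}\le\eps\le c$, where $c=c(\delta)>0$, and in the first model for diameters from $\Theta(\log n)$ upwards. The fastest previous approximation scheme in CONGEST takes $\Ot((\sqrt n+D)/\eps)$ rounds, and previous streaming lower bounds stop at $\log n/\log\log n$ passes. If the two directions of an edge may differ in cost by a factor $\lambda$, all our bounds hold with $\lambda/\eps$ in place of $1/\eps$.
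\end{abstract}

\tableofcontents

\section{Introduction}

For constant $\eps$, the complexity of $(1+\eps)$-approximate single-source shortest paths (SSSP) in undirected graphs is known up to polylogarithmic factors in the main distributed and streaming models. This is due to Becker, Forster, Karrenbauer, and Lenzen~\cite{BFKL}. Their algorithms take $\Ot((\sqrt n+D)\eps^{-3})$ rounds in the Broadcast CONGEST model, $\Ot(\eps^{-2})$ rounds in the Broadcast Congested Clique, and $\Ot(\eps^{-2})$ streaming passes with $\Ot(n)$ space.\footnote{$\Ot(\cdot)$ and $\widetilde\Omega(\cdot)$ suppress factors polylogarithmic in the number $n$ of nodes, and $D$ is the hop diameter. For Monte Carlo algorithms in Broadcast CONGEST, \cite{BFKL} states the dependence $\eps^{-3/2}$.} They work by solving the more general \emph{transshipment} problem, which is minimum-cost flow without capacities.

The price of accuracy has remained open. It has been lowered to $\Ot(1/\eps)$ passes~\cite{AJJST} and, for transshipment, to $\Ot((\sqrt n+D)/\eps)$ CONGEST rounds~\cite{GKZ}. The second bound reflects the fact that every iteration of a first-order method communicates a whole new vector. Two questions arise. Does the total communication have to grow with $1/\eps$? And does the number of iterations have to grow linearly in $1/\eps$?

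We show that the total communication need not grow, apart from logarithmic factors, and that the number of iterations must grow almost linearly.

\subparagraph*{Our Contributions and Results}
There are three technical contributions.
\begin{enumerate}
\item[(C1)] We give an algorithm for transshipment and SSSP that makes $\Ot(n)$ edges public over the course of $\Ot(1/\eps)$ iterations and needs no other communication.
\item[(C2)] We combine it with a scaling scheme in which the overlay network is only ever computed up to a factor of $2$. This removes $\eps$ from the $\sqrt n$ term altogether.
\item[(C3)] We show that deciding reachability in a digraph with $h$ layers, with $n^{1+c}$ bits of two-party communication, takes $h^{1-\delta}$ rounds. Thus breadth-first search is almost optimal on such graphs.
\end{enumerate}
As in~\cite{BFKL}, we allow the two directions of an edge to differ in weight by a factor $\lambda\ge1$. Undirected graphs have $\lambda=1$. For positive, polynomially bounded integer weights we obtain the following results.
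\begin{enumerate}
\item[(R1)] With high probability, a $(1+\eps)$-approximate shortest-path tree can be computed within these bounds.
\begin{enumerate}
\item \emph{Broadcast CONGEST model:} $\Ot(\sqrt n+D\lambda/\eps)$ rounds (Theorem~\ref{thm:congest}). For $\lambda=1$ this meets the $\widetilde\Omega(\sqrt n)$ lower bound of~\cite{DHK} whenever $\eps\ge D/\sqrt n$.
\item \emph{Broadcast Congested Clique model:} $\Ot(\lambda/\eps)$ rounds (Theorem~\ref{thm:clique}), compared with $\Ot(\lambda^2/\eps^2)$ in~\cite{BFKL}.
\item \emph{Multipass Streaming model:} $\Ot(\lambda/\eps)$ passes and $O(n\log^2n)$ words (Theorem~\ref{thm:stream}). For $\lambda=1$, this number of passes was already known~\cite{AJJST,AHS}.
\end{enumerate}
Bounds (b) and (c) also hold for transshipment. In Broadcast CONGEST, our algorithm solves transshipment in $\Ot(n+D\lambda/\eps)$ rounds.
\item[(R2)] For every $\delta>0$ there is $c>0$ such that, for $1/c\le\lambda/\eps\le n^c$, approximating a single distance already has the following cost (Theorem~\ref{thm:lower}).
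\begin{enumerate}
\item \emph{CONGEST model, even without the broadcast restriction:} $D(\lambda/\eps)^{1-\delta}$ rounds for $n^{1/3}\le D\le\sqrt n$. For smaller $D$ this quantity is below $\sqrt n$.
\item \emph{Broadcast Congested Clique model:} $(\lambda/\eps)^{1-\delta}$ rounds.
\item \emph{Multipass Streaming model:} $(\lambda/\eps)^{1-\delta}$ passes, even with $n^{1+c}$ space.
\end{enumerate}
\end{enumerate}

In particular, no bound in (R1) holds with a smaller power of $\lambda/\eps$. We do not know whether the loss $\delta$ can be replaced by a polylogarithmic factor. Some restriction on $\eps$ and $D$ in (R2) is unavoidable because of the exact algorithms discussed below, but we have not determined the largest possible ranges. Our algorithms are randomized, whereas the transshipment algorithms of~\cite{BFKL,GKZ} are deterministic. They also use exponential internal computation, which the three models do not charge for.

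\subparagraph*{Related Work on the Transshipment Problem}
Zuzic~\cite{Zuz} isolated the boosting principle behind~\cite{BFKL}, and Rozho\v{n} et al.~\cite{RGHZL} obtained deterministic approximate SSSP in $\Ot((\sqrt n+D)\eps^{-2})$ CONGEST rounds. The accelerated algorithms of~\cite{AJJST,GKZ} are based on box-simplex games. At the other extreme, Blikstad et al.~\cite{BBEMN} solve transshipment exactly with $\Ot(n)$ communication by the center-of-gravity method, using one round per cutting plane; see also~\cite{VWW}. We use their volume argument, but we run the cutting-plane method internally on a growing sample.

\subparagraph*{Comparison to Sampling-Based Algorithms}
Doubling the sampling rate of violated constraints is Clarkson's idea~\cite{Cla}. Assadi~\cite{Ass} used it for approximate matching, and Assadi, Hoppenworth, and Sundaresan~\cite{AHS} combined it with a spanner and an averaging argument for SSSP; see~\cite{OV} for general linear programs. The algorithm of~\cite{AHS} is the closest to ours. It draws $\Ot(n/\eps)$ fresh edges in each of $\Ot(1/\eps)$ iterations. We keep a single sample and bound its size by a compression argument, in the spirit of~\cite{FW}, applied to the entire execution.

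\subparagraph*{Further Related Work}
Exact SSSP takes $\Ot(\sqrt n+D+n^{2/5+o(1)}D^{2/5})$ rounds~\cite{CF}. For example, at $D=n^{2/5}$ and $\eps=n^{-1/10}$ this is about $n^{0.56}$, the bound of~\cite{GKZ} is about $n^{0.6}$, and ours is $\Ot(\sqrt n)$. With $\Ot(n)$ space, exact SSSP takes $n^{1/3+o(1)}$ passes~\cite{HLMT}. The best previous lower bound for that much space is $\Omega(\log n/\log\log n)$ passes, for reachability~\cite{GO} and for constant-factor approximation of distances~\cite{AHS}. Section~\ref{sec:lbover} credits the ingredients of our lower bound.

\section{General Approach for Solving Transshipment}\label{sec:general}

Let $G=(V,E,w)$ be a connected bidirected graph on $n$ nodes, so every arc has a reverse arc. The weights are integers in $[1,W]$, and $w(u,v)\le\lambda w(v,u)$ for a known integer $\lambda$. The demands $b\in\ZZ^V\setminus\{0\}$ sum to zero. We assume that $1/\eps$ is an integer and that $W$, $\lambda$, $1/\eps$, and $\|b\|_1$ are at most $\poly(n)$. Logarithms are binary. ``With high probability'' means with probability $1-n^{-C}$ for any desired constant $C$.

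Fix a node $s$. A \emph{potential} is a vector $y\in\RR^V$ with $y_s=0$. It is \emph{feasible for} $H\subseteq E$ if $y_v-y_u\le w(u,v)$ for all $(u,v)\in H$, and \emph{feasible} if it is feasible for $E$. For strongly connected $(V,H)$, let $\OPT(H)$ be the least cost of a nonnegative flow on $H$ with net inflow $b_v$ at each node $v$. By linear programming duality,
\[
\OPT(H)=\max\{b^Ty: y\text{ is feasible for }H\}.
\]
Since all weights are at least $1$, we have $\OPT(H)\ge\OPT(E)\ge\|b\|_1/2$. Our goal is a sparse set $H$ and a feasible $y$ with $\OPT(H)\le(1+\eps)b^Ty$. An optimal flow on $H$ and the potential $y$ then form a $(1+\eps)$-approximate primal-dual pair.

\subsection{Overview of the Approach}

We describe the algorithm in terms of \emph{posting} arcs, which means making them and their weights known to everyone. Section~\ref{sec:impl} implements posting in each model.

The algorithm produces a sequence of potentials of large value such that each arc is violated by only $O(\log n)$ of them. A spanner ensures that no violation exceeds a factor $O(\lambda\log n)$. The average of $\Ot(\lambda/\eps)$ such potentials is therefore almost feasible.

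To limit the number of violations, an arc doubles its probability of being posted whenever it is violated, and all later potentials respect the posted arcs. To limit the number of posted arcs, we choose the potentials by a cutting-plane method. It makes $O(n\log n)$ cuts in total, however many iterations there are. The whole sequence of potentials thus has a description of $O(n\log^2n)$ bits, and we can afford a union bound over all sequences.

\subsection{Spanners and Central Potentials}

Give each edge the smaller of its two weights, and take a spanner of stretch $O(\log n)$ with $O(n\log n)$ edges~\cite{BS}. By~\cite[Section~5]{BFKL}, it can be computed deterministically and made known to all nodes in $O(\log^2n)$ rounds of the Broadcast Congested Clique. It can also be computed in $O(\log n)$ passes with $O(n\log n)$ words. Let $S$ contain both arcs of each spanner edge. For every arc $(u,v)$, the set $S$ contains a $u$-$v$ path of weight at most $\rho\,w(u,v)$, where $\rho=O(\lambda\log n)$. Hence
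\begin{equation}\label{eq:width}
y_v-y_u\le\rho\,w(u,v)\qquad\text{for all $(u,v)\in E$ and all $y$ feasible for $S$.}
\end{equation}

Set $\eta=\eps/10$ and fix a guess $\gamma\ge\|b\|_1/2$ for the optimum. We say that $y$ \emph{violates} the arc $(u,v)$ if $y_v-y_u>w(u,v)+\eta$.

\begin{lemma}\label{lem:center}
There is a deterministic rule, computable in $O(n+|H|)$ words, that assigns a potential $y(H)$ to each $H\supseteq S$ with $\OPT(H)\ge\gamma$, such that:
\begin{enumerate}
\item[(i)] the entries of $y(H)$ are multiples of $\eta/4$ of absolute value at most $nW+1$;
\item[(ii)] $b^Ty(H)\ge(1-2\eta)\gamma$, and $y(H)_v-y(H)_u\le\rho\,w(u,v)+\eta$ for all $(u,v)\in E$;
\item[(iii)] if we start with $H=S$ and repeatedly add an arc violated by the current $y(H)$, then at most $M=O(n\log n)$ arcs can be added before $\OPT(H)<\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $K$ be the polytope of potentials that are feasible for $H$ and satisfy $b^Ty\ge(1-\eta)\gamma$. It lies in the $(n-1)$-dimensional cube of radius $nW$ around $0$. It contains the cube of radius $\eta/4$ around $o=(1-\eta/2)y^*$, where $y^*$ is optimal for $H$. Indeed, every arc of $H$ has slack at least $\eta/2$ at $o$, and the objective on this cube is at least $(1-\eta/2)\gamma-\eta\|b\|_1/4\ge(1-\eta)\gamma$.

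Let $y(H)$ be the average of the points of $K$ on a grid of spacing $g$, rounded to multiples of $\eta/4$. Put $\zeta=2g/\eta$. By convexity, the union of the grid cells centered at these points lies between $o+(1-\zeta)(K-o)$ and $o+(1+\zeta)(K-o)$. For $\zeta\le1/n$ it therefore differs from $K$ in an $O(n\zeta)$ fraction of the volume. So for a suitable $g=1/\poly(n)$, every entry of $y(H)$ is within $\eta/2$ of the corresponding entry of the centroid of $K$. We can compute $y(H)$ one entry at a time by enumerating the grid, with counters of $O(n\log n)$ bits.

The centroid lies in $K$. Together with \eqref{eq:width} and $\|b\|_1\le2\gamma$, this gives (i) and (ii). If $y(H)$ violates an arc, then the constraint of this arc cuts off the centroid. By Gr\"unbaum's theorem~\cite{Gru}, a halfspace that misses the centroid of a convex body contains at most a $1-1/e$ fraction of its volume. The volume of $K$ starts at no more than $(2nW)^{n-1}$ and is at least $(\eta/2)^{n-1}$ while $\OPT(H)\ge\gamma$. This proves (iii).
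\end{proof}

\subsection{Generic Algorithm}

Let $\mu=\lceil2\log n\rceil$ and $T=\lceil\rho\mu/\eta\rceil$. The following procedure tests the guess $\gamma$.

\medskip
\noindent\begin{minipage}{\linewidth}
\hrule\smallskip
\textbf{Algorithm} \texttt{test}$(\gamma)$
\begin{enumerate}
\item Set $H:=S$. Give each arc $e$ a counter $c_e:=0$ and an independent random threshold $\tau_e\in\{0,\dots,\mu\}$ with $\Pr[\tau_e\le a]=2^{a-\mu}$ for $0\le a\le\mu$.
\item For $t=1,\dots,T$:
\begin{enumerate}
\item Post every arc with $c_e=\tau_e$ that has not been posted in this call.
\item While $\OPT(H)\ge\gamma$ and $y(H)$ violates an arc posted in this call, add the lexicographically first such arc to $H$.
\item If $\OPT(H)<\gamma$, return $H$.
\item Set $y^t:=y(H)$, and increment $c_e$ for every arc $e$ that $y^t$ violates.
\end{enumerate}
\item Return $y:=\frac{1}{(1+2\eta)T}\sum_{t=1}^Ty^t$.
\end{enumerate}
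\hrule
\end{minipage}
\medskip

Only Step~2(a) needs communication. Anyone who knows $S$, $b$, and the posted arcs can compute $H$ and $y^t$.

\paragraph*{Correctness}
\begin{lemma}\label{lem:correct}
Algorithm \emph{\texttt{test}} returns either a set $H$ of $O(n\log n)$ arcs with $\OPT(H)<\gamma$, or a feasible potential $y$ with $b^Ty\ge(1-4\eta)\gamma$.
\end{lemma}
\begin{proof}
The bound on $|H|$ is Lemma~\ref{lem:center}(iii). Once $c_e=\tau_e$, the arc $e$ is posted and no later $y^t$ violates it. Hence $c_e\le\tau_e\le\mu$ at all times. By Lemma~\ref{lem:center}(ii), every arc $(u,v)$ satisfies
\[
\frac1T\sum_{t}(y^t_v-y^t_u)\le w(u,v)+\eta+\frac{\mu\rho}{T}\,w(u,v)\le(1+2\eta)\,w(u,v).
\]
So $y$ is feasible, and $b^Ty\ge(1-2\eta)\gamma/(1+2\eta)\ge(1-4\eta)\gamma$.
\end{proof}

\paragraph*{Bounding the number of posted arcs}
\begin{lemma}\label{lem:total}
With high probability, a call of \emph{\texttt{test}} posts $O(n\log^2n)$ arcs.
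\end{lemma}
\begin{proof}
The expected number of arcs with $\tau_e=0$ is at most $1$, so with high probability there are $O(\log n)$ of them.

The \emph{history} of an execution consists of the number of times Step~2(d) is performed and the list of arcs added to $H$, each with the iteration in which it is added. There are at most $(T+1)(n^2T+1)^M=2^{O(n\log^2n)}$ histories. A history determines all the potentials $y^t$, and thus the final value $a_e$ of each counter.

Fix a history and let $Z=\{e:a_e\ge1\}$. If the execution has this history, then $\tau_e\ge a_e$ for all $e$, and every posted arc has $\tau_e=a_e$. For $e\in Z$, let $Y_e$ be $0$, $2$, or $1$ according to whether $\tau_e<a_e$, $\tau_e=a_e$, or $\tau_e>a_e$. As $\Pr[\tau_e=a]\le\Pr[\tau_e<a]$ for $a\ge1$, each $Y_e$ has expectation at most $1$. By independence, so does $\prod_{e\in Z}Y_e$. If this history occurs and $\ell$ or more arcs of $Z$ are posted, the product is at least $2^\ell$. By Markov's inequality, this has probability at most $2^{-\ell}$. A union bound over all histories with $\ell=\Theta(n\log^2n)$ completes the proof.
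\end{proof}

For the Broadcast Congested Clique we also need to know that the arcs to be posted do not concentrate on a few nodes.

\begin{lemma}\label{lem:local}
With high probability, the following holds after every iteration $t$ and for every $U\subseteq V$: the sum of $2^{c_e-\mu}$ over the arcs inside $U$ that $y^t$ violates is $O(|U|\log n)$.
\end{lemma}
\begin{proof}
Fix $t$, $U$, and a possible restriction $y'$ of $y^t$ to $U$. Let $Z$ be the set of arcs inside $U$ violated by $y'$. Condition on the thresholds outside $Z$, and consider the modified execution in which no arc of $Z$ is ever posted. This execution is now fixed.

If the real execution has $y^t|_U=y'$, then it has posted no arc of $Z$ up to iteration $t$, so the two executions agree up to that point. This requires $\tau_e\ge a_e$ for all $e\in Z$, where $a_e\ge1$ is the counter after iteration $t$ of the modified execution. The probability of this is zero if some $a_e>\mu$. Otherwise it is
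\[
\prod_{e\in Z}(1-2^{a_e-1-\mu})\le\exp\Big(-\tfrac12\sum_{e\in Z}2^{a_e-\mu}\Big).
\]
By Lemma~\ref{lem:center}(i), there are $n^{O(k)}$ triples $(t,U,y')$ with $|U|=k$. The claim follows by a union bound.
\end{proof}

A search over $\gamma$ gives the main result of this section.

\begin{theorem}\label{thm:transshipment}
Given $S$ and $b$, one can compute a set $H$ of $O(n\log n)$ arcs and a feasible potential $y$ with $\OPT(H)\le(1+\eps)b^Ty$ by $O(\log n)$ calls of \emph{\texttt{test}}. These calls take $O(\lambda\eps^{-1}\log^3n)$ iterations and, with high probability, post $O(n\log^3n)$ arcs in total.
\end{theorem}
\begin{proof}
Consider the guesses $\gamma_a=(1+a\eta)\|b\|_1/2$ for integers $a\ge0$. The guess $\gamma_0$ always yields a potential, because $\OPT(H)\ge\gamma_0$. A guess above $nW\|b\|_1\ge\OPT(S)$ always yields a set. A binary search with $O(\log n)$ calls therefore finds an $a$ for which $\gamma_a$ yielded a potential $y$ and $\gamma_{a+1}$ yielded a set $H$. By Lemma~\ref{lem:correct},
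\[
\OPT(H)<(1+\eta)\gamma_a\le\frac{1+\eta}{1-4\eta}\,b^Ty\le(1+\eps)\,b^Ty.
\]
The cost follows from the choice of $T$ and Lemma~\ref{lem:total}.
\end{proof}

\section{Single-Source Shortest Paths}\label{sec:sssp}

A transshipment from $s$ approximates the distances only on average. To get a guarantee for every node, we follow~\cite{BFKL} and repeatedly discard the nodes whose primal and dual values are close. No rounding of flows is needed, because Theorem~\ref{thm:transshipment} already returns a sparse subgraph. Note that every feasible potential satisfies $y_v\le\dist(s,v)$.

\begin{theorem}\label{thm:sssp}
Given $S$, one can compute a spanning tree $\mathcal T$ rooted at $s$ and a feasible potential $y$ with $\dist_{\mathcal T}(s,v)\le(1+\eps)y_v$ for all $v$. This takes $O(\log n)$ applications of Theorem~\ref{thm:transshipment} with accuracy $\eps/4$ and no further communication.
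\end{theorem}
\begin{proof}
Start with $U=V\setminus\{s\}$. While $U\ne\emptyset$, apply Theorem~\ref{thm:transshipment} with demand $1$ on $U$, demand $-|U|$ at $s$, and demand $0$ elsewhere. The result $(H,y)$ satisfies
\[
\sum_{v\in U}\big(\dist_H(s,v)-y_v\big)\le\frac\eps4\sum_{v\in U}\dist(s,v),
\]
and every term on the left is nonnegative. Remove from $U$ all $v$ with $\dist_H(s,v)\le(1+\eps)y_v$. A node that remains has a term larger than $\frac{\eps}{1+\eps}\dist_H(s,v)\ge\frac\eps2\dist(s,v)$. So $\sum_{v\in U}\dist(s,v)$ is at least halved, and $U$ is empty after $O(\log n)$ repetitions. Return a shortest-path tree of the union of the sets $H$, and the entrywise maximum of the potentials, which is again feasible.
\end{proof}

\section{Implementation in Distributed and Streaming Models}\label{sec:impl}

The thresholds need not be drawn in advance. Whenever a counter takes a new value $a$, including the initial value $0$, we can flip a coin with success probability $\Pr[\tau_e=a\mid\tau_e\ge a]\le2^{a-\mu}$ to decide whether $e$ is posted. This gives the same distribution of executions, regardless of who flips the coin.

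\subsection{Broadcast Congested Clique}

\subparagraph*{Model}
Each node knows its incident arcs, their weights, and its own demand. In a round, each node sends one message of $O(\log n)$ bits, which all nodes receive. Internal computation is free. For SSSP, each node must learn a distance estimate and its parent in the tree.

\begin{theorem}\label{thm:clique}
In the Broadcast Congested Clique model, a $(1+\eps)$-approximate primal-dual pair for transshipment and a $(1+\eps)$-approximate shortest-path tree can be computed in $\Ot(\lambda/\eps)$ rounds with high probability.
\end{theorem}
\begin{proof}
We first make $S$ and $b$ known to all nodes. It remains to implement an iteration in $O(\log n)$ rounds. Both endpoints of an arc can maintain its counter. In the first iteration, the head of each arc flips its coin.

In a later iteration, give each newly violated arc the load $2^{c_e-\mu}$. By Lemma~\ref{lem:local}, each set $U$ spans load at most $C|U|\log n$ for a constant $C$. We now peel off nodes. In each round, every remaining node whose arcs to and from remaining nodes have load at most $4C\log n$ announces this, takes charge of these arcs, and leaves. If both endpoints of an arc leave together, the one with the smaller identifier takes it. At least half of the remaining nodes leave in each round, so this takes $O(\log n)$ rounds. Each node then flips the coins of its arcs. By a Chernoff bound, it has $O(\log n)$ arcs to post with high probability.
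\end{proof}

\subsection{Broadcast CONGEST Model}

\subparagraph*{Model}
Here the message of a node reaches only its neighbors in $G$. In the CONGEST model, a node may in addition send different messages to different neighbors. In either model, any $m$ messages can be delivered to all nodes in $O(m+D)$ rounds by pipelining on a breadth-first search tree~\cite{Pel}.

\subparagraph*{Transshipment and Overlay Networks}
An \emph{overlay} is a weighted bidirected graph on a subset of the nodes in which each node knows its incident arcs and their weights.

\begin{corollary}\label{cor:overlay}
On a connected overlay with $k\ge\sqrt n$ nodes and weight ratio at most $\lambda$, Theorems~\ref{thm:transshipment} and~\ref{thm:sssp} can be implemented in $\Ot(k+D\lambda/\eps)$ rounds with high probability. In particular, transshipment on $G$ takes $\Ot(n+D\lambda/\eps)$ rounds.
\end{corollary}
\begin{proof}
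The spanner and the demands require $O(\log^2n)$ simulated clique rounds, each costing $O(k+D)$ rounds. An iteration that posts $m$ arcs costs $O(m+D)$ rounds. There are $\Ot(\lambda/\eps)$ iterations and $\Ot(k)$ posted arcs in total.
\end{proof}

\subparagraph*{Single-Source Shortest Paths}
The usual overlay has about $\sqrt n$ nodes, and computing its weights to accuracy $\eps$ by the standard method costs about $\sqrt n/\eps$ rounds. We avoid this cost by approximating \emph{reduced} weights within a factor of $2$ and moving the potential only halfway, as in the exact algorithms of~\cite{KS,FN}.

Let $\dist^h$ denote the least length of a path with at most $h$ arcs. We use Nanongkai's bounded-hop algorithm in the following form.

\begin{lemma}[\cite{Nan}]\label{lem:hop}
Let the arcs have nonnegative, polynomially bounded integer lengths $\ell$, and let $C\subseteq V$ and $h\le n$. With high probability, in $\Ot(|C|+h+D)$ rounds any two nodes $x,x'\in C$ can both learn a value $c(x,x')\in\ZZ\cup\{\infty\}$ with $c(x,x')\le2\dist^h_\ell(x,x')$. If this value is finite, it is at least the length of some $x$-$x'$ path with at most $3h$ arcs.
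\end{lemma}
\begin{proof}
For each power of two $q$ between $1/(4h)$ and $\poly(n)$, let $d_q$ be the distance under the positive lengths $\lfloor\ell/q\rfloor+1$. Let $c(x,x')$ be the minimum of $\lfloor q\,d_q(x,x')\rfloor$ over all $q$ with $d_q(x,x')\le3h$. The last claim follows because $\ell$ is integral. Let $\Delta=\dist^h_\ell(x,x')$ be finite. If $\Delta>0$, the scale with $\Delta/(2h)<q\le\Delta/h$ gives $d_q\le\Delta/q+h\le3h$ and $q\,d_q\le2\Delta$. If $\Delta=0$, a scale $q<1/h$ gives $c(x,x')=0$.

For each source in $C$ and each scale, the values $d_q\le3h$ are found by a search of $3h$ steps in which each node broadcasts at most once. With random starting delays, all searches together take $\Ot(|C|+h+D)$ rounds~\cite{Nan}. Repeating them with all arcs reversed gives the same values to the other endpoints.
\end{proof}

\begin{theorem}\label{thm:congest}
In the Broadcast CONGEST model, $(1+\eps)$-approximate distances from $s$ and a $(1+\eps)$-approximate shortest-path tree can be computed in $\Ot(\sqrt n+D\lambda/\eps)$ rounds with high probability.
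\end{theorem}
\begin{proof}
It suffices to achieve the ratio $1+6\eps$ for $\eps\le1/6$. Multiply all weights by $1/\eps$, so that $\eps\dist(s,v)\ge1$ for $v\ne s$. Let $h=\lceil\sqrt n\rceil$. Let $C$ contain $s$ and each other node independently with probability $\Theta(\log n/h)$. With high probability, $|C|=\Theta(\sqrt n\log n)$ and every ordered pair of nodes has a shortest path on which any $h$ consecutive nodes include a node of $C$. Call these paths \emph{good}.

We maintain an integral feasible potential $y$ on $G$, initially $y=0$. Each node knows its own entry, those of its neighbors, and those on $C$. A phase has four steps.
\begin{enumerate}
\item Apply Lemma~\ref{lem:hop} to the reduced weights $\ell(u,v)=w(u,v)-(y_v-y_u)\ge0$.
\item For distinct $x,x'\in C$, set
\[
w'(x,x')=c(x,x')+y_{x'}-y_x,\qquad w''(x,x')=\min\{w'(x,x'),\,\lambda w'(x',x)\}.
\]
The finite values of $w''$ define an overlay $G''$.
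\item Apply Theorem~\ref{thm:sssp} to $G''$, obtaining a tree $\mathcal T$ and a potential $z$.
\item Set $\bar y_x=\lfloor(y_x+z_x)/2\rfloor$ for $x\in C$, and replace $y$ by $v\mapsto\min_{x\in C}(\bar y_x+\dist(x,v))$.
\end{enumerate}

\emph{The overlay.} Reversing a path multiplies its weight by at most $\lambda$. So each finite $w''(x,x')$ is at least the weight of an $x$-$x'$ path in $G$ with at most $3h$ arcs. Also $w''(x,x')\le2\dist^h(x,x')-(y_{x'}-y_x)$. Summing this along a good path gives
\begin{equation}\label{eq:overlay}
\dist(x,x')\le\dist_{G''}(x,x')\le2\dist(x,x')-(y_{x'}-y_x).
\end{equation}
Thus $G''$ is connected. It has positive, polynomially bounded integer weights, and its weight ratio is at most $\lambda$ by the definition of $w''$. Corollary~\ref{cor:overlay} therefore applies to Step~3.

\emph{The update.} Since $z$ is feasible for $G''$, inequality \eqref{eq:overlay} and integrality give $\bar y_{x'}-\bar y_x\le\dist(x,x')$. Hence the new $y$ agrees with $\bar y$ on $C$, and it is an integral feasible potential. Moreover, a minimizer $x$ in Step~4 can be replaced by the last node of $C$ on the good path from $x$ to $v$. So $h$ rounds of Bellman--Ford carry out Step~4, and a phase takes $\Ot(\sqrt n+D\lambda/\eps)$ rounds.

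\emph{Progress.} Suppose that $y_v\ge(1-g)\dist(s,v)$ for all $v$, where $0\le g\le1$. By \eqref{eq:overlay} and Theorem~\ref{thm:sssp}, $z_x\ge(1-\eps)\dist(s,x)$. Rounding down loses at most $\eps\dist(s,x)$. Thus $\bar y_x\ge(1-g')\dist(s,x)$ for $g'=(g+3\eps)/2$. By the triangle inequality, the new $y$ satisfies this bound at all nodes. Starting from $g=1$, we reach $g\le4\eps$ after $\lceil\log(1/\eps)\rceil$ phases. In one further phase, \eqref{eq:overlay} shows that
\[
\dist_{\mathcal T}(s,x)\le(1+\eps)(1+4\eps)\dist(s,x)\le(1+6\eps)\dist(s,x)\qquad\text{for all }x\in C.
\]

\emph{The tree.} Give each $x\in C$ the label $\dist_{\mathcal T}(s,x)$ and all other nodes the label $\infty$. Run $3h$ rounds of Bellman--Ford, and let $L$ be the final labels. The good paths from $s$ show that $L(v)\le(1+6\eps)\dist(s,v)$.

Every $v\ne s$ has a neighbor $u$ with $L(u)+w(u,v)\le L(v)$. If the label of $v$ was lowered, take the neighbor that lowered it last. Otherwise $v\in C$, and we take the predecessor of $v$ on the path of at most $3h$ arcs that underlies the arc of $\mathcal T$ entering $v$. Each $v$ picks any neighbor satisfying the inequality as its parent. Since weights are positive and $L(s)=0$, this gives a tree in which the path to $v$ has weight at most $L(v)$.
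\end{proof}

\subsection{Multipass Streaming}

\subparagraph*{Model}
The edges arrive in arbitrary order, each with its two weights. We count the passes over this stream and the number of $O(\log n)$-bit words of memory.

\begin{theorem}\label{thm:stream}
In the Multipass Streaming model, a $(1+\eps)$-approximate primal-dual pair for transshipment and a $(1+\eps)$-approximate shortest-path tree can be computed in $\Ot(\lambda/\eps)$ passes, using $O(n\log^2n)$ words with high probability.
\end{theorem}
\begin{proof}
During a call of \texttt{test} we store $S$, $b$, the posted arcs, and the history. Iteration $t$ takes one pass. When an arc $e$ arrives, we recompute $y^1,\dots,y^{t-1}$ from the history, one after the other, and so obtain $c_e$. If $t=1$ or $y^{t-1}$ violates $e$, we flip the coin for $e$. Lemmas~\ref{lem:center} and~\ref{lem:total} give the space bound. Optimal flows on $H$ can be computed in $O(|H|)$ words by successive shortest paths, and the $O(\log n)$ sets kept in Theorem~\ref{thm:sssp} have $O(n\log^2n)$ arcs together.
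\end{proof}

\section{Lower Bounds in Distributed and Streaming Models}\label{sec:lower}

\subsection{Overview of the Construction}\label{sec:lbover}

We build a reachability instance by repeating one operation on two smaller instances $A$ and $B$. Many families of copies of $B$ are packed onto the same nodes. Copies of $A$, placed before and after them, select one family. An algorithm cannot afford to work on all families at once, so it has to solve $A$ before it can start on $B$. The numbers of rounds roughly add, and the number of layers becomes that of $B$ plus twice that of $A$. We use an unbalanced recursion in which this factor $2$ is paid rarely.

Packing paths along straight lines in a lattice goes back to Hesse~\cite{Hes}. Hiding the relevant part of a dense graph between two recursively hard selectors was used in~\cite{CKPSSY,AS}. Giving each level of the recursion its own lattice would make our graph superpolynomially large. Instead, all levels share one lattice of constant dimension, and a Lipschitz certificate of non-reachability keeps them from interfering. We prove hardness for queries and transfer it to communication by the lifting theorem of~\cite{CFKMP}.

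\subsection{A Function That Needs Many Rounds of Queries}

Fix a set $Q$ of size $r\ge2$. We define partial Boolean functions $F_{i,j}$ for $i,j\ge0$. If $i=0$ or $j=0$, then $F_{i,j}$ is a single variable. Otherwise the input consists of disjoint blocks: an input $A_\theta$ of $F_{i-1,j-1}$ for each $\theta\in Q$, and an input $B_{\theta,a}$ of $F_{i-1,j}$ for all $\theta,a\in Q$. The input is \emph{valid} if all blocks are valid and exactly one block $A_{\theta^*}$ has value $1$. Its value is then the OR of the values of the blocks $B_{\theta^*,a}$, $a\in Q$.

We also define a random valid input $X$ of value $0$ together with a \emph{key}. The key is a variable whose flip gives a valid input of value $1$. For a single variable, $X=0$ and the key is that variable. Otherwise, draw all blocks and their keys independently, and call the result the \emph{blank input}. Draw $\theta^*,a^*\in Q$ uniformly and independently. Obtain $X$ by flipping the key of $A_{\theta^*}$. The key of $X$ is the key of $B_{\theta^*,a^*}$.

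A query algorithm reads a set of variables in each round, chosen according to its coins and the earlier answers. It is defined on all bit strings, valid or not. Put
\[
\nu=\frac1{\log r},\qquad\Gamma(i,j)=\sum_{l<j}\binom il2^{-l}.
\]
Then $r^\nu=2$, and $\Gamma(i,j)=\Gamma(i-1,j)+\frac12\Gamma(i-1,j-1)$ for $i,j\ge1$.

\begin{lemma}\label{lem:query}
Suppose that a query algorithm, run on the random input $X$ of $F_{i,j}$, makes $q_t$ queries in expectation in round $t$ and reads the key with probability $p$. Then
\[
\sum_t\Big(\frac{q_t}{r^i}\Big)^\nu\ge\Gamma(i,j)\Big(\frac{p}{16^i}\Big)^\nu.
\]
\end{lemma}
\begin{proof}
The claim is trivial if $j=0$ or $p=0$. For $i=0$ it follows from $p\le\sum_tq_t$ and $\nu\le1$. For $i,j\ge1$ we use induction on $i$.

Compare the real run on $X$ with the run on the blank input with the same coins. The blank run is independent of $(\theta^*,a^*)$, and the real run is independent of $a^*$. Let $T_\theta\le\infty$ be the first round in which the blank run reads the key of $A_\theta$. The two runs make the same queries up to and including round $T_{\theta^*}$. Let $\theta'\in Q$ be a further independent uniform index.

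Let $t_1$ be the first round with $\Pr[T_{\theta^*}\le t_1]\ge p/4$, or the last round if there is no such round. Split the sum in the lemma into $S_1$, over $t\le t_1$, and $S_2$, over $t>t_1$. Write $P=(p/16^i)^\nu$.

\emph{An algorithm for a block $B$.} Given a random input of $F_{i-1,j}$, use it as $B_{\theta^*,a^*}$, draw everything else, and simulate the real run. Stop after any round $t<t_1$ in which the key of $A_{\theta^*}$ or of $A_{\theta'}$ is read. This happens exactly if $\min\{T_{\theta^*},T_{\theta'}\}<t_1$, which has probability less than $p/2$. So we read the key of the given input with probability at least $p/2$.

In a round $t>t_1$ we make at most $q_t/r$ queries to the given input in expectation, since the real run is independent of $a^*$. If we reach a round $t\le t_1$, then $T_{\theta'}\ge t$ and our queries are those of the blank run. Let $m_t$ be the number of queries of the blank run in round $t$. The expected number of queries to the given input is then at most
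\[
r^{-2}\,\mathbb E[m_t\mathbf 1_{T_{\theta'}\ge t}]=r^{-2}\,\mathbb E[m_t\mathbf 1_{T_{\theta^*}\ge t}]\le q_t/r^2.
\]
The induction hypothesis and $r^\nu=2$ give
\begin{equation}\label{eq:B}
\tfrac12S_1+S_2\ge\Gamma(i-1,j)P.
\end{equation}
If $t_1$ is the last round, then $S_2=0$ and $S_1\ge2\Gamma(i-1,j)P\ge\Gamma(i,j)P$, as required. So we may assume that $\Pr[T_{\theta^*}\le t_1]\ge p/4$.

\emph{An algorithm for a block $A$.} Given a random input of $F_{i-1,j-1}$, draw $\theta^*$ and $\theta'$, and do nothing if they are equal. Otherwise use the given input as $A_{\theta'}$, draw everything else, and simulate the real run for $t_1$ rounds. As $\theta'$ is independent of the real run, we make at most $q_t/r$ queries to the given input in round $t$ in expectation. We read its key whenever $\theta'\ne\theta^*$ and $T_{\theta'}\le\min\{T_{\theta^*},t_1\}$. By the symmetry between $\theta'$ and $\theta^*$, this has probability at least $\frac12(1-\frac1r)\frac p4\ge\frac p{16}$. The induction hypothesis gives $S_1\ge\Gamma(i-1,j-1)P$. Adding half of this inequality to \eqref{eq:B} proves the lemma.
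\end{proof}

\subsection{Computing the Function by a Small Layered Graph}

From now on, each variable of $F_{i,j}$ is the inner product modulo $2$ of two strings of $m$ bits, one held by Alice and one by Bob. We take $Q=\{0,\dots,R-1\}^d$, so that $r=R^d$. All norms below are Euclidean.

A \emph{gadget} is a digraph on a fixed finite set of points $(t,x,z)\in\ZZ\times\ZZ^d\times\ZZ$. We call $t$ the time, $x$ the position, $z$ the height, and $(t,x)$ the \emph{site} of a node. The nodes with a common time form a layer, and every arc leads from one layer to the next. The first layer consists of the source $(0,0,0)$. The last layer consists of the sink, which has position and height $0$. The arcs between two consecutive layers depend only on Alice's input or only on Bob's. The \emph{length} of a gadget is the number of its layers minus one. It can be much smaller than the time of the sink.

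\begin{definition}\label{def:gadget}
For positive integers $\sigma$ and $\Theta$, a gadget \emph{computes $F$ with type $(\sigma,\Theta)$} if the following holds on every valid input.
\begin{enumerate}
\item[(G1)] All nodes have $0\le t\le\Theta$, $\|x\|\le\sigma\Theta$, and $|z|\le\sigma^2\Theta$. Along each arc, $\|\Delta x\|\le\sigma\Delta t$ and $|\Delta z|\le\sigma^2\Delta t$.
\item[(G2)] If $F=1$, the sink is reachable from the source.
\item[(G3)] For all $\alpha,\beta\in\{0,1\}$, except for $(\alpha,\beta)=(0,1)$ when $F=1$, there is an \emph{$(\alpha,\beta)$-barrier}. This is a real function $\phi$ on the sites, equal to $\alpha$ at the source and $\beta$ at the sink, such that no arc leaves the set of nodes with $z\ge\phi(t,x)$, and such that any two sites satisfy
\begin{equation}\label{eq:lip}
|\Delta\phi|\le\sigma\|\Delta x\|+\sigma^2|\Delta t|.
\end{equation}
\end{enumerate}
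\end{definition}

If $F=0$, a $(0,1)$-barrier shows that the sink is not reachable. Increasing $\sigma$ or $\Theta$ preserves all three conditions.

\begin{lemma}\label{lem:base}
For each integer $g\ge1$, a single variable is computed by a gadget of length $L_0=2\lceil m/g\rceil$ and type $(2^{g+1},L_0)$.
\end{lemma}
\begin{proof}
Split the two strings into pieces of at most $g$ bits. A node at an even time stores the inner product of the pieces read so far. An arc of Alice appends her next piece, and an arc of Bob updates the inner product and forgets the piece. In the last layer, keep only the node for the value $1$, as the sink. In each layer, place the nodes at height $0$ and at the points $0,1,\dots$ of the first coordinate axis. Then (G1) and (G2) hold.

For (G3), set $\phi=0$ on all nodes reachable from the source if $\alpha=0$, and on the sink if $\beta=0$. Set $\phi=1$ elsewhere. Distinct nodes have distinct sites, and for distinct sites the right side of \eqref{eq:lip} is at least $1$.
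\end{proof}

\begin{lemma}\label{lem:compose}
Let $i,j\ge1$. Suppose that $F_{i-1,j-1}$ and $F_{i-1,j}$ are computed by gadgets of type $(\sigma,\Theta)$ and of lengths $L_A$ and $L_B$. Then $F_{i,j}$ is computed by a gadget of type $(25dR\sigma,7\Theta)$ and length $2L_A+L_B+4$.
\end{lemma}
\begin{proof}
\emph{Construction.} The new gadget has five parts: the source, a left part, a middle part, a right part, and the sink. Consecutive parts are separated by time exactly $\Theta$. Within a part, we measure time from its first layer.

The left and the right part each contain, for every $\theta\in Q$, the gadget for the block $A_\theta$ with all positions shifted by $8\sigma\Theta\theta$. For the middle part, define
\[
\ell_\theta(t,x)=8\sigma\langle\theta,x\rangle-16\sigma^2\|\theta\|^2t.
\]
For all $\theta,a\in Q$, the middle part contains the image of the gadget for $B_{\theta,a}$ under the map
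\[
(t,x,z)\mapsto\big(t,\,x',\,z+\ell_\theta(t,x')\big),\qquad x'=x+8\sigma\Theta a+4\sigma t\theta.
\]
Nodes that coincide are identified. We add arcs from the source to the sources of all left gadgets, and from the sinks of all right gadgets to the sink. For all $\theta$ and $a$, we add an arc from the sink of the left $A_\theta$ to the source of $B_{\theta,a}$, and an arc from the sink of $B_{\theta,a}$ to the source of the right $A_\theta$. The claimed length and (G2) are immediate.

\emph{Condition (G1).} Write $\varrho=dR$, which bounds the norms of the elements of $Q$. The total time is at most $7\Theta$. Outside the middle part, positions have norm at most $9\varrho\sigma\Theta$ and heights have absolute value at most $\sigma^2\Theta$. In the middle part, positions have norm at most $13\varrho\sigma\Theta$. Hence every $\theta\in Q$ satisfies $|\ell_\theta|\le120\varrho^2\sigma^2\Theta$ at all middle sites, and middle heights have absolute value at most $121\varrho^2\sigma^2\Theta$. These bounds give (G1) for all nodes and for the arcs between parts, which take time $\Theta$. Along a middle arc, the position changes by at most $5\varrho\sigma\Delta t$, and the height by at most $(1+40\varrho^2+16\varrho^2)\sigma^2\Delta t$. The remaining arcs have only been translated.

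\emph{Combining barriers.} By (G1) and \eqref{eq:lip}, a barrier of a gadget of type $(\sigma,\Theta)$ has absolute value at most $3\sigma^2\Theta$. Shift several such gadgets by $8\sigma\Theta a$ for distinct $a\in Q$. Positions in different gadgets are then at least $6\sigma\Theta$ apart, so the union $\psi$ of their barriers still satisfies \eqref{eq:lip}. It extends to all of $\RR\times\RR^d$, keeping \eqref{eq:lip} and the bound $3\sigma^2\Theta$. To obtain the extension at $(t,x)$, minimize $\psi(t',x')+\sigma\|x-x'\|+\sigma^2|t-t'|$ over the sites $(t',x')$ and truncate at $3\sigma^2\Theta$.

\emph{The barrier.} Fix a valid input, let $\theta^*$ be its selected index, and let $(\alpha,\beta)$ be a pair as in (G3). Choose barriers of the following kinds for the smaller gadgets.
\[
\begin{array}{c|ccc}
&\text{left }A_\theta&B_{\theta,a}&\text{right }A_\theta\\\hline
\theta=\theta^*&(\alpha,\alpha)&(\alpha,\beta)&(\beta,\beta)\\
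\theta\ne\theta^*&(\alpha,1)&\text{none}&(0,\beta)
\end{array}
\]
They exist because $A_\theta$ has value $0$ for $\theta\ne\theta^*$, and because all $B_{\theta^*,a}$ have value $0$ if $(\alpha,\beta)=(0,1)$. Let $\phi$ be $\alpha$ at the source, $\beta$ at the sink, and the union of the chosen barriers on the left and right parts. Let $\psi$ be the extended union of the barriers of the $B_{\theta^*,a}$, shifted by $8\sigma\Theta a$. On the middle part, set
\[
\phi(t,x)=\ell_{\theta^*}(t,x)+\psi(t,x-4\sigma t\theta^*).
\]
Two middle sites satisfy $|\Delta\phi|\le9\varrho\sigma\|\Delta x\|+21\varrho^2\sigma^2|\Delta t|$. Two sites in different parts satisfy $|\Delta t|\ge\Theta$ and $|\Delta\phi|\le126\varrho^2\sigma^2\Theta$. So \eqref{eq:lip} holds everywhere with $25\varrho\sigma$ in place of $\sigma$.

\emph{No arc leaves $U=\{z\ge\phi\}$.} On the left and right gadgets and on each $B_{\theta^*,a}$, the set $U$ is exactly the set defined by the chosen barrier. This settles the arcs inside these gadgets. By the table, every arc between two parts has its tail outside $U$ or its head inside $U$.

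It remains to consider an arc of $B_{\theta,a}$ with $\omega=\theta-\theta^*\ne0$. Let $(\Delta t,\Delta x,\Delta z)$ be its displacement before the map is applied. Along its image, the height minus $\ell_{\theta^*}$ changes by
\[
\Delta z+8\sigma\langle\omega,\Delta x\rangle+16\sigma^2\|\omega\|^2\Delta t\ \ge\ \big(16\|\omega\|^2-8\|\omega\|-1\big)\sigma^2\Delta t.
\]
The argument of $\psi$ changes by $(\Delta t,\Delta x+4\sigma\omega\Delta t)$, so $\psi$ changes by at most $(4\|\omega\|+2)\sigma^2\Delta t$. Since $\|\omega\|\ge1$, we have $16\|\omega\|^2-12\|\omega\|-3>0$. Thus the height minus $\phi$ increases along the arc, and the arc does not leave $U$.
\end{proof}

By induction, $F_{i,j}$ is computed by a gadget of type $(\sigma_i,\Theta_i)$ and length $L(i,j)$, where
\begin{equation}\label{eq:size}
\sigma_i=2^{g+1}(25dR)^i,\qquad\Theta_i=7^iL_0,\qquad L(i,j)+2=(L_0+2)\sum_{l\le j}\binom il2^l.
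\end{equation}
By (G1), each layer has at most $(3\sigma_i\Theta_i)^{d+2}$ nodes.

\subsection{A Trade-off Between Rounds and Communication}

We use the following round-preserving lifting theorem, stated for the inner product.

\begin{theorem}[{\cite[Theorem~5.1]{CFKMP}}]\label{thm:lift}
Let $N\ge2$, and let $m\ge C_0\log N$ for a suitable absolute constant $C_0$. Suppose that Alice and Bob each hold $N$ strings of $m$ bits, and let $X\in\{0,1\}^N$ list the inner products of corresponding strings. For every public-coin protocol with $\tau$ rounds and $C\le2mN$ bits, there is a randomized query algorithm with $\tau$ rounds and $O(C/m+1)$ queries in total with the following property. On each $X$, its output is within total variation distance $2^{-\Omega(m)}$ of the transcript of the protocol on uniformly random strings with inner products $X$.
\end{theorem}

\begin{theorem}\label{thm:comm}
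For every $\delta\in(0,1)$ there is $c>0$ such that the following holds for all large $n$ and all $1/c\le h\le n^c$. There is a gadget with at most $n$ nodes and length at most $h$ for which every public-coin protocol that decides whether the source reaches the sink, with error at most $1/3$ and at most $n^{1+c}$ bits, needs more than $h^{1-\delta}$ rounds.
\end{theorem}
\begin{proof}
\emph{Parameters.} Let $k=2^{\lceil4/\delta\rceil}$, $\xi=1/(10k)$, and $d=20k$. Implicit constants may depend on $\delta$, and $c$ is chosen last. Take $m=\Theta(\log n)$ as required by Theorem~\ref{thm:lift} for $N=n^3$, and $g=\lfloor\xi\log n/(4d+8)\rfloor$. Then $L_0=O(1)$.

Let $j\ge1$ be maximal with $(L_0+2)2^{j+1}\binom{kj}{j}\le h$, and let $i=kj$. By \eqref{eq:size}, $L(i,j)\le h$. Since $k^j\le\binom{kj}j$ and $\binom{k(j+1)}{j+1}\le k2^k\binom{kj}j$, we have
\begin{equation}\label{eq:j}
8^j\le h^{3\delta/4},\qquad\binom ij=\Omega(2^{-j}h),\qquad i\le kc\log n.
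\end{equation}
In particular, any factor $2^{O(i)}$ is at most $n^{\xi/4}$ if $c$ is small enough. Set $R=\lfloor n^{(1-\xi)/(i(d+2))}\rfloor$, which is at least $2$ for small $c$. The number of nodes of the gadget for $F_{i,j}$ is at most
\[
(h+1)(3\sigma_i\Theta_i)^{d+2}\le(h+1)\cdot O(n^{\xi/4})\cdot(175d)^{i(d+2)}\cdot n^{1-\xi}\le n.
\]
Moreover, $n\ge r^i\ge2^{-di}n^{(1-\xi)d/(d+2)}\ge n^{1-3\xi}$, and hence
\begin{equation}\label{eq:r}
r^{i+j}\ge n^{(1-3\xi)(1+10\xi)}\ge n^{1+4\xi}.
\end{equation}
The function $F_{i,j}$ has at most $(r+r^2)^i\le n^3$ variables. We add unused variables until there are exactly $n^3$.

\emph{The bound.} A protocol with $\tau$ rounds as in the statement computes $F_{i,j}$ on all valid inputs. By Theorem~\ref{thm:lift}, so does a query algorithm with $\tau$ rounds, $q=O(n^{1+c})$ queries, and error $1/3+o(1)$. This algorithm behaves identically on $X$ and on $X$ with its key flipped unless it reads the key. It therefore reads the key with probability $p\ge1/3-o(1)\ge1/4$. By \eqref{eq:r}, $4\cdot16^iq\le r^{i+j}$. Lemma~\ref{lem:query} now gives
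\[
\tau\ge\Gamma(i,j)\Big(\frac{r^i}{4\cdot16^iq}\Big)^\nu\ge\frac{\Gamma(i,j)}{2^j}\ge\binom i{j-1}4^{-j}\ge\frac1k\binom ij4^{-j}.
\]
By \eqref{eq:j}, this is $\Omega(h^{1-3\delta/4})$, which exceeds $h^{1-\delta}$ for $h\ge1/c$.
\end{proof}

\subsection{Consequences for the Three Models}

The network below is of the kind used in~\cite{DHK}. Deriving a multiplicative factor $D$ from a bound on the number of rounds of a protocol follows an idea of~\cite{NDP}.

\begin{theorem}\label{thm:lower}
For every $\delta\in(0,1)$ there is $c>0$ such that the following holds for all large $n$ and $1/c\le\lambda/\eps\le n^c$. Consider a randomized algorithm that, with probability at least $2/3$, outputs a number between $\dist(s,s')$ and $(1+\eps)\dist(s,s')$ for two given nodes $s,s'$ of a graph as in Section~\ref{sec:general} with at most $n$ nodes. It needs
\begin{enumerate}
\item[(a)] at least $D(\lambda/\eps)^{1-\delta}$ CONGEST rounds on some network of hop diameter $\Theta(D)$, for each integer $D$ with $n^{1/3}\le D\le\sqrt n$;
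\item[(b)] at least $(\lambda/\eps)^{1-\delta}$ rounds in the Broadcast Congested Clique model;
\item[(c)] at least $(\lambda/\eps)^{1-\delta}$ passes in the Multipass Streaming model with $n^{1+c}$ words.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $c_0\le1/10$ be the constant of Theorem~\ref{thm:comm} for $\delta/2$, and let $c\le c_0/10$ be small enough. Put $h=\lambda/\eps$. Take the gadget with at most $N$ nodes and length $L\le h$, where $N$ is chosen below. With $N^{1+c_0}$ bits it needs more than $h^{1-\delta/2}$ rounds. As $h\ge1/c$, this exceeds $h^{1-\delta}$ by any constant factor that we need.

\emph{The network.} Let $\Lambda$ be a multiple of an integer $J\ge1$. Replace each node of the gadget by a path of $\Lambda$ edges of weight $1$, whose nodes lie in \emph{columns} $0,\dots,\Lambda$. Place Alice's arcs, including the fixed ones, in column $0$, and Bob's arcs in column $\Lambda$. Each gets weight $K=3(h+1)\Lambda$, and its reverse gets weight $\lambda K$. Add a \emph{highway}, which is a path with one node in each of the columns $0,\Lambda/J,\dots,\Lambda$, and join each highway node to all other nodes of its column. All edges at highway nodes have weight $K(h+\lambda+1)$. Let $s$ and $s'$ be the copies of the source and the sink in column $0$.

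If the source reaches the sink, then $\dist(s,s')\le KL+(L+1)\Lambda$. Otherwise every $s$-$s'$ path visits a highway node or uses a reversed arc, so $\dist(s,s')\ge K(L+\lambda+1)$. Since $\eps L\le\lambda$,
\[
(1+\eps)\big(KL+(L+1)\Lambda\big)\le K(L+\lambda)+2(L+1)\Lambda<K(L+\lambda+1).
\]
The output of the algorithm therefore decides reachability.

\emph{Parts (b) and (c).} Take $\Lambda=J=1$ and $N=\lfloor n/2\rfloor-1$. In the clique, Alice simulates column $0$ and Bob simulates column $1$, with two messages of $O(n\log n)$ bits per round. In the streaming model, they exchange the memory twice per pass. An algorithm with fewer than $h^{1-\delta}$ rounds or passes thus gives a protocol with $O(h^{1-\delta})$ rounds and $O(n^{1+2c}\log n)\le N^{1+c_0}$ bits. This is a contradiction.

\emph{Part (a).} Take $N=\lceil n^{1/2-c_0/8}\rceil$ and $J=D$, and let $\Lambda$ be the largest multiple of $D$ not exceeding $n/(3N)$. The network has at most $n$ nodes. Its hop diameter is at least $D$ and at most $O(D+\Lambda/D)=O(D)$. Suppose that the algorithm takes $T<Dh^{1-\delta}\le n^{1/2+c}$ rounds. Then $T\le\Lambda/4$ and $T\log n=o(N^{1+c_0})$.

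Let $a_t$ be the message sent in round $t$ from a column less than $t$ to a column greater than $t$. Let $b_t$ be the message sent in round $t$ from a column greater than $\Lambda-t$ to a column less than $\Lambda-t$. Only highway edges skip a column, so each of these is a single, possibly empty, message. By induction on $t$, Alice can compute the state after round $t$ of every node in a column less than $\Lambda-t$ from her input, the public coins, and $b_1,\dots,b_t$. In this computation, the influence of a message spreads by at most one hop per round.

The sender of $a_t$ lies in a column at most $\Lambda/4$, and the recipient of any $b_{t'}$ lies in a column at least $3\Lambda/4-\Lambda/D$. They are at least $D/2-1$ hops apart. So Alice can compute $a_t$ from the messages $b_{t'}$ with $t'\le t-D/2$, and the symmetric statement holds for Bob. The players can therefore exchange their messages in batches of $\lfloor D/2\rfloor$ rounds. At the end, Alice knows the outputs of $s$ and $s'$. This protocol has $O(1+T/D)=O(h^{1-\delta})$ rounds and $O(T\log n)$ bits, which is again a contradiction.
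\end{proof}

The distance between two nodes is a special case of both SSSP and transshipment, so Theorem~\ref{thm:lower} applies to both problems. Approximating it takes $\widetilde\Omega(\sqrt n)$ CONGEST rounds already on networks of diameter $O(\log n)$~\cite{DHK}. On networks of diameter $O(D)$ with $\log n\le D\le\sqrt n$, the two bounds combine to $\widetilde\Omega(\sqrt n+D(\lambda/\eps)^{1-\delta})$. This matches Theorem~\ref{thm:congest} up to the factor $(\lambda/\eps)^\delta$ and polylogarithmic factors.

\begin{thebibliography}{99}\small

\bibitem{Ass} S.~Assadi. A simple $(1-\eps)$-approximation semi-streaming algorithm for maximum (weighted) matching. \emph{SOSA}, 2024.

\bibitem{AHS} S.~Assadi, G.~Hoppenworth, and J.~Sundaresan. Better bounds for semi-streaming single-source shortest paths. arXiv:2507.17841, 2025.

\bibitem{AJJST} S.~Assadi, A.~Jambulapati, Y.~Jin, A.~Sidford, and K.~Tian. Semi-streaming bipartite matching in fewer passes and optimal space. \emph{SODA}, 2022. arXiv:2011.03495.

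\bibitem{AS} S.~Assadi and J.~Sundaresan. Hidden permutations to the rescue: multi-pass streaming lower bounds for approximate matchings. \emph{FOCS}, 2023.

\bibitem{BS} S.~Baswana and S.~Sen. A simple and linear time randomized algorithm for computing sparse spanners in weighted graphs. \emph{Random Structures \& Algorithms} 30(4), 2007.

\bibitem{BFKL} R.~Becker, S.~Forster, A.~Karrenbauer, and C.~Lenzen. Near-optimal approximate shortest paths and transshipment in distributed and streaming models. \emph{SIAM J. Comput.} 50(3), 2021. arXiv:1607.05127.

\bibitem{BBEMN} J.~Blikstad, J.~van den Brand, Y.~Efron, S.~Mukhopadhyay, and D.~Nanongkai. Nearly optimal communication and query complexity of bipartite matching. \emph{FOCS}, 2022. arXiv:2208.02526.

\bibitem{CF} N.~Cao and J.~T. Fineman. Parallel exact shortest paths in almost linear work and square root depth. \emph{SODA}, 2023.

\bibitem{CFKMP} A.~Chattopadhyay, Y.~Filmus, S.~Koroth, O.~Meir, and T.~Pitassi. Query-to-communication lifting using low-discrepancy gadgets. \emph{SIAM J. Comput.} 50(1), 2021. arXiv:1904.13056.

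\bibitem{CKPSSY} L.~Chen, G.~Kol, D.~Paramonov, R.~R. Saxena, Z.~Song, and H.~Yu. Almost optimal super-constant-pass streaming lower bounds for reachability. \emph{STOC}, 2021.

\bibitem{Cla} K.~L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. \emph{J. ACM} 42(2), 1995.

\bibitem{DHK} A.~Das Sarma, S.~Holzer, L.~Kor, A.~Korman, D.~Nanongkai, G.~Pandurangan, D.~Peleg, and R.~Wattenhofer. Distributed verification and hardness of distributed approximation. \emph{SIAM J. Comput.} 41(5), 2012.

\bibitem{FW} S.~Floyd and M.~Warmuth. Sample compression, learnability, and the Vapnik--Chervonenkis dimension. \emph{Machine Learning} 21, 1995.

\bibitem{FN} S.~Forster and D.~Nanongkai. A faster distributed single-source shortest paths algorithm. \emph{FOCS}, 2018. arXiv:1711.01364.

\bibitem{GKZ} C.~Grunau, R.~Kyng, and G.~Zuzic. Acceleration for distributed transshipment and parallel maximum flow. arXiv:2511.06581, 2025.

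\bibitem{Gru} B.~Gr\"unbaum. Partitions of mass-distributions and of convex bodies by hyperplanes. \emph{Pacific J. Math.} 10, 1960.

\bibitem{GO} V.~Guruswami and K.~Onak. Superlinear lower bounds for multipass graph processing. \emph{Algorithmica} 76(3), 2016.

\bibitem{Hes} W.~Hesse. Directed graphs requiring large numbers of shortcuts. \emph{SODA}, 2003.

\bibitem{HLMT} G.~Hoppenworth, G.~Z. Li, S.~Mahabadi, and J.~Tarnawski. Semi-streaming reachability and shortest paths in $n^{1/3+o(1)}$ passes. arXiv:2611.05061, 2026.

\bibitem{KS} P.~N. Klein and S.~Subramanian. A randomized parallel algorithm for single-source shortest paths. \emph{J. Algorithms} 25(2), 1997.

\bibitem{Nan} D.~Nanongkai. Distributed approximation algorithms for weighted shortest paths. \emph{STOC}, 2014. arXiv:1403.5171.

\bibitem{NDP} D.~Nanongkai, A.~Das Sarma, and G.~Pandurangan. A tight unconditional lower bound on distributed random walk computation. \emph{PODC}, 2011.

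\bibitem{OV} \'E.~Objois and A.~Vladu. Adaptive sparsification for linear programming. arXiv:2510.08348, 2025.

\bibitem{Pel} D.~Peleg. \emph{Distributed Computing: A Locality-Sensitive Approach}. SIAM, 2000.

\bibitem{RGHZL} V.~Rozho\v{n}, C.~Grunau, B.~Haeupler, G.~Zuzic, and J.~Li. Undirected $(1+\eps)$-shortest paths via minor-aggregates: near-optimal deterministic parallel and distributed algorithms. \emph{STOC}, 2022. arXiv:2204.05874.

\bibitem{VWW} S.~S. Vempala, R.~Wang, and D.~P. Woodruff. The communication complexity of optimization. \emph{SODA}, 2020. arXiv:1906.05832.

\bibitem{Zuz} G.~Zuzic. A simple boosting framework for transshipment. \emph{ESA}, 2023. arXiv:2110.11723.

\end{thebibliography}

\end{document}
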